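\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\Mn}[1][n]{\mathbb M_{#1}}
\newcommand{\un}[1][n]{\mathcal U_{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\title{Isometries of noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all linear isometries, surjective or not, between the $L_p$-spaces of two arbitrary von Neumann algebras for $0<p<\infty$, $p\ne2$. Each of them is determined by a partial isometry, a normal Jordan embedding, and a positive left inverse of this embedding, and all such data occur. When the first algebra has no abelian summand, we do not even need linearity: every distance preserving map is affine, also for $p\le1$, and we find its form.

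This settles the classification problem left open by Watanabe and Sherman. It extends the theorems of Yeadon \cite{yea} on semifinite algebras, of Sherman \cite{she-sur,she} on surjective isometries and on approximately semifinite algebras, and of Junge, Ruan, and Sherman \cite{jrs} on $2$-isometries.
\end{abstract}

\maketitle

\section{Introduction}

Let $\MM$ and $\NN$ be von Neumann algebras of any type and let $0<p<\infty$. We write $L_p(\MM)$ for Haagerup's $L_p$-space of $\MM$. It is spanned by its positive elements, which are the powers $\varphi^{1/p}$ of the normal positive functionals $\varphi\in\MM_*^+$, and $\|\varphi^{1/p}\|_p^p=\varphi(1)$. For the algebra of all operators on a Hilbert space it is the Schatten class. By an isometry we mean a map which preserves $\|\cdot\|_p$-distances. It is never assumed to be surjective, and it is linear only when we say so.

We call a triple $(w,J,F)$ {\em admissible} if
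\begin{enumerate}[(i)]
\item $J\colon\MM\to\NN$ is an injective normal Jordan $*$-homomorphism;
\item $F\colon\NN\to\MM$ is a normal positive linear map with $F\circ J=\mathrm{id}_\MM$ and with support $J(1)$, that is, for $y\ge0$ we have $F(y)=0$ if and only if $J(1)yJ(1)=0$;
\item $w\in\NN$ is a partial isometry with $w^*w=J(1)$.
\end{enumerate}
We prove the following two theorems.

\begin{theorem}\label{main}
Let $0<p<\infty$, $p\ne2$. For every linear isometry $T\colon L_p(\MM)\to L_p(\NN)$ there is a unique admissible triple $(w,J,F)$ such that
\begin{equation}\label{typ}
T(\varphi^{1/p})=w\,(\varphi\circ F)^{1/p},\qquad\varphi\in\MM_*^+.
\end{equation}
Conversely, for every admissible triple there is a unique linear isometry $T$ which satisfies \eqref{typ}.
\end{theorem}

Below, $s(c)$ is the support of a positive element $c$, and $X,Y\in L_p(\NN)$ are called {\em orthogonal}, written $X\perp Y$, if $XY^*=X^*Y=0$.

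\begin{theorem}\label{nonlin}
Let $0<p<\infty$, $p\ne2$, and suppose that $\MM$ has no nonzero abelian direct summand. A map $\phi\colon L_p(\MM)\to L_p(\NN)$ is an isometry if and only if
$$
\phi(X)=\phi(0)+T_1\big(c^{1/p}X\big)+T_2\big((1-c)^{1/p}X^*\big),\qquad X\in L_p(\MM),
$$
where $0\le c\le1$ is a central element of $\MM$, and $T_1\colon L_p(s(c)\MM)\to L_p(\NN)$ and $T_2\colon L_p(s(1-c)\MM)\to L_p(\NN)$ are linear isometries with mutually orthogonal ranges.
\end{theorem}

The hypothesis on $\MM$ is necessary, see Remark \ref{sharp}. Theorem \ref{main} also shows that the existence of a linear isometry $L_p(\MM)\to L_p(\NN)$ does not depend on $p\ne2$, and that for $p\ge1$ the range is always contractively complemented (Corollary \ref{cor}).

The problem goes back to Banach and Lamperti \cite{lam}, who described the linear isometries of commutative $L_p$-spaces. Arazy \cite{ara} treated Schatten classes, and in 1981 Yeadon \cite{yea} solved the problem for semifinite algebras and $p\ge1$. For general algebras the case $p=1$ goes back to Kirchberg \cite{kir}, see also \cite{she}. For $p>1$, complete answers were obtained under an extra assumption on the map. Sherman \cite{she-sur} described the surjective isometries, and Junge, Ruan, and Sherman \cite{jrs} described those $T$ for which $T\otimes\mathrm{id}_{\Mn[2]}$ is isometric too.

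Without such assumptions, Watanabe \cite{wat,wat-pr} approached the problem through an extension property of Mackey--Gleason type for orthogonally additive functions. Sherman \cite{she} introduced the form \eqref{typ}, written in terms of the positive projection $J\circ F$, and called such isometries {\em typical}. Using variants of the extension property, he obtained the classification for approximately semifinite $\MM$, a class which includes the semifinite and the hyperfinite algebras. He left open whether all linear isometries are typical and whether all admissible triples define isometries. To our knowledge, both questions have remained open for general algebras of type III. Theorem \ref{main} answers them and includes the range $0<p<1$. Our proof avoids the extension property, and we do not decide whether it holds in general.

The method has a parallel in the recent work of Plevnik and Rani \cite{pr} on nonsurjective isometries of Grassmann spaces. Such an isometry carries metric configurations forward but cannot pull them back. Plevnik and Rani therefore recognize orthogonality by the {\em existence} of a configuration, namely a copy of a unitary group in one of the equidistance sets from \cite{gehse}, and then reduce to finite dimension. We recognize orthogonality by Lemma \ref{clark}, and also reduce to finite dimension. Apart from its abelian part, $\MM$ is a direct sum of algebras $\MM_0\otimes\Mn$ with $n\ge2$, and each $x\in L_p(\MM_0)$ gives a copy $x\otimes\un$ of the unitary group on a sphere centered at $0$. On the span of one copy, Yeadon's argument splits an isometry into a multiplicative and an antimultiplicative part.

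The difficulty is to compare the splittings of different copies when there is no trace. We show in Lemma \ref{glue} that they are all compatible, because we can move any two rank one matrices into an orthogonal position without changing the relevant supports of their images. Each of the two parts is then a bimodule map, and modular theory finishes the proof, as in \cite{jrs}. Only preservation of orthogonality is used, so we also obtain the form of all bounded separating maps (Theorem \ref{sep}), which was found for semifinite algebras in \cite{hrw,lmz}. In Theorem \ref{nonlin} the case $p\le1$ requires a separate argument, since $L_p(\NN)$ is not strictly convex. There the same copies force the second differences of $\phi$ to grow quadratically, and hence to vanish.

\section{Preliminaries}

We recall some standard facts, valid for all $0<p<\infty$; see \cite{terp,fk,jx}. The spaces $L_p(\MM)$ lie in the $*$-algebra of measurable operators affiliated with the core of $\MM$, and they satisfy H\"older's inequality. We identify $L_1(\MM)$ with $\MM_*$ and put $\tr\varphi=\varphi(1)$. For $p\le1$ the function $\|\cdot\|_p^p$ is subadditive, while for $p>1$ the norm is strictly convex.

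Each $X\in L_p(\MM)$ has a polar decomposition $X=u|X|$ with $u\in\MM$. Its left and right supports are $\ell(X)=uu^*$ and $r(X)=u^*u$. We have $XY^*=0$ if and only if $r(X)r(Y)=0$, and $X^*Y=0$ if and only if $\ell(X)\ell(Y)=0$. If $X\perp Y$, then $|X+Y|=|X|+|Y|$, and the supports of $X+Y$ are the sums of the corresponding supports of $X$ and $Y$. If projections $f_\alpha$ increase to $f$, then $Xf_\alpha\to Xf$ and $f_\alpha X\to fX$.

For $\varphi\in\MM_*^+$ with support $e$, the spaces $\varphi^{1/p}\MM$ and $\MM\varphi^{1/p}$ are dense in $eL_p(\MM)$ and $L_p(\MM)e$, respectively. The modular group of $\varphi$ on $e\MM e$ is $\sigma_t^\varphi(b)=\varphi^{it}b\varphi^{-it}$. If $b$ is an entire element for this group, then
\begin{equation}\label{ana}
\varphi^{1/p}b=\sigma^\varphi_{-i/p}(b)\,\varphi^{1/p}.
\end{equation}
We identify $L_p(e\MM e)$ with $eL_p(\MM)e$, $L_p(\MM_0\otimes\Mn)$ with $L_p(\MM_0)\otimes\Mn$, and $L_p(\MM^\op)$ with $L_p(\MM)$, products being reversed in the last case.

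The following result is due to Raynaud and Xu \cite[Theorem A.1]{rx}.

\begin{lemma}\label{clark}
Let $0<p<\infty$, $p\ne2$, and $X,Y\in L_p(\MM)$. Then
$$
X\perp Y\iff\|X+Y\|_p^p+\|X-Y\|_p^p=2\|X\|_p^p+2\|Y\|_p^p.
$$
In particular, real-linear isometries preserve orthogonality.
\end{lemma}

Next we state theorems of Takesaki \cite{tak} and of Pedersen and Takesaki \cite{pt}. All weights in this paper are faithful, normal, and semifinite.

\begin{lemma}\label{take}
\begin{enumerate}[(a)]
\item Let $\Psi$ be a weight on $\NN$, and let $\NN_0$ be a $\sigma^\Psi$-invariant unital von Neumann subalgebra on which $\Psi$ is semifinite. Then there is a faithful normal conditional expectation $E\colon\NN\to\NN_0$ with $\Psi\circ E=\Psi$, and the modular group of $\Psi|_{\NN_0}$ is the restriction of $\sigma^\Psi$.
\item If two weights $\Phi$ and $\Phi'$ on $\MM$ have the same modular group, then $\Phi'=\Phi(c\,\cdot)$ for a nonsingular positive operator $c$ affiliated with the center of $\MM$.
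\end{enumerate}
\end{lemma}

A faithful normal conditional expectation $E\colon\NN\to\NN_0$ induces an inclusion of the cores, and thereby linear isometries $L_p(\NN_0)\to L_p(\NN)$. They preserve products, adjoints, supports, and $\tr$, and they send $\omega^{1/p}$ to $(\omega\circ E)^{1/p}$; see \cite[Section 2]{jx}.

We use these maps in the following way. Let $\pi\colon\MM\to\NN$ be a normal $*$-homomorphism or $*$-antihomomorphism with kernel $(1-g)\MM$, where $g$ is a central projection. Let $E\colon\pi(1)\NN\pi(1)\to\pi(\MM)$ be a faithful normal conditional expectation, and let $c\in\MM$ be positive and central with $s(c)=g$. We call
$$
F(y)=c\,(\pi|_{g\MM})^{-1}\big(E(\pi(1)y\pi(1))\big),\qquad y\in\NN,
$$
a {\em weighted expectation} for $\pi$ with {\em density} $c$. It is normal and positive, its support is $\pi(1)$, and $F(\pi(b))=cb$. Let $\iota\colon L_p(g\MM)\to L_p(\NN)$ be the linear isometry induced by $\pi$ and $E$, and put $T_F(X)=\iota(c^{1/p}X)$. Then
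\begin{equation}\label{tf}
T_F(\varphi^{1/p})=(\varphi\circ F)^{1/p},\qquad s(\varphi\circ F)=\pi(s(\varphi)),\qquad\|T_FX\|_p^p=\tr(c|X|^p).
\end{equation}
Moreover, $T_F(aXb)$ equals $\pi(a)T_F(X)\pi(b)$ if $\pi$ is a homomorphism, and $\pi(b)T_F(X)\pi(a)$ if $\pi$ is an antihomomorphism.

Finally, the type decomposition gives
\begin{equation}\label{dec}
\MM=\MM^{(1)}\oplus\MM^{(2)}\oplus\MM^{(3)}\oplus\cdots,
\end{equation}
where $\MM^{(1)}$ is abelian and each $\MM^{(n)}$ is zero or of the form $\MM_0\otimes\Mn$. Indeed, we take the summand of type $\mathrm I_n$ for each finite $n$, and add the summands of types $\mathrm I_\infty$, II, and III, whose units can be halved, to $\MM^{(2)}$. The space $L_p(\MM)$ is the $\ell_p$-sum of the mutually orthogonal spaces $L_p(\MM^{(n)})$.

\section{Splitting for separating maps}

In this section and the next one, $0<p<\infty$ is arbitrary. A bounded linear map $T\colon L_p(\MM)\to L_p(\NN)$ is {\em separating} if $X\perp Y$ implies $TX\perp TY$. We call it {\em direct} if
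$$
XY^*=0\implies TX(TY)^*=0\qquad\text{and}\qquad X^*Y=0\implies(TX)^*TY=0,
$$
and {\em anti-direct} if it is direct as a map on $L_p(\MM^\op)$. We begin with Yeadon's argument \cite{yea} for matrices.

\begin{lemma}\label{mat}
Let $S\colon\Mn\to L_p(\NN)$ be a linear map such that $a\perp b$ implies $S(a)\perp S(b)$. Then $S=S'+S''$, where $S'$ and $S''$ are linear, $S'(a)\perp S''(b)$ for all $a,b\in\Mn$, and for unit vectors $\xi,\eta\in\CC^n$ the following hold.
\begin{enumerate}[(a)]
\item The projections $\ell(S'(\xi\eta^*))$ and $r(S''(\xi\eta^*))$ do not depend on $\eta$.
\item The projections $r(S'(\xi\eta^*))$ and $\ell(S''(\xi\eta^*))$ do not depend on $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S(I)=wB$ be the polar decomposition. For a projection $q\in\Mn$ the sum $S(I)=S(q)+S(I-q)$ is orthogonal. Hence $j(q)=r(S(q))$ is a subprojection of $r(B)$ which commutes with $B$, and $S(q)=wBj(q)$. The projections span $\Mn$, and $wBy=0$ implies $r(B)y=0$. Therefore $j$ extends to a linear map $\Mn\to\NN$ with $S(a)=wBj(a)$.

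This map sends mutually orthogonal projections to mutually orthogonal projections, so it is a Jordan $*$-homomorphism. By \cite[Theorem 3.3]{sto}, $j=j'+j''$, where $j'$ is a $*$-homomorphism, $j''$ is a $*$-antihomomorphism, $j'(I)j''(I)=0$, and both take values in the von Neumann algebra generated by $j(\Mn)$. In particular, their values commute with $B$. Put $S'=wBj'$ and $S''=wBj''$. The left and right supports of $S'(\xi\eta^*)$ are $wj'(\xi\xi^*)w^*$ and $j'(\eta\eta^*)$, while those of $S''(\xi\eta^*)$ are $wj''(\eta\eta^*)w^*$ and $j''(\xi\xi^*)$. All assertions follow.
\end{proof}

\begin{lemma}\label{glue}
Suppose that $\MM=\MM_0\otimes\Mn$ with $n\ge2$, and let $T$ be separating. Then there is a projection $z\in\NN$ such that $T'=zT$ is direct, $T''=(1-z)T$ is anti-direct, and $T'X\perp T''Y$ for all $X,Y\in L_p(\MM)$.
\end{lemma}

\begin{proof}
For each $x\in L_p(\MM_0)$ we apply Lemma \ref{mat} to $S_x(a)=T(x\otimes a)$. Let $x,y\in L_p(\MM_0)$, and let $\xi,\eta,\xi',\eta'$ be unit vectors. If $\xi\perp\xi'$ and $\eta\perp\eta'$, then $x\otimes\xi\eta^*\perp y\otimes\xi'\eta'^*$. The supports of $S_x'(a)$ and $S_x''(a)$ lie under those of $S_x(a)$. So, in this case,
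\begin{equation}\label{part}
S_x'(\xi\eta^*),\ S_x''(\xi\eta^*)\quad\perp\quad S_y'(\xi'\eta'^*),\ S_y''(\xi'\eta'^*).
\end{equation}

Now let the four unit vectors be arbitrary. By Lemma \ref{mat}, the projections $\ell(S_x'(\xi\eta^*))$ and $\ell(S_y''(\xi'\eta'^*))$ do not change when we change $\eta$ and $\xi'$. Since $n\ge2$, we can thus arrange that $\xi\perp\xi'$ and $\eta\perp\eta'$, and \eqref{part} shows that the two projections are orthogonal. The right supports are treated in the same way, by changing $\xi$ and $\eta'$. Consequently,
$$
S_x'(a)\perp S_y''(b),\qquad x,y\in L_p(\MM_0),\ a,b\in\Mn.
$$
Let $z$ be the supremum of all projections $\ell(S_x'(a))$. Then $T'(x\otimes a)=S_x'(a)$ and $T''(x\otimes a)=S_x''(a)$, so $T'$ and $T''$ have mutually orthogonal ranges. Both are separating, because the supports of $T'X$ and $T''X$ lie under those of $TX$.

We next show that $T'$ is direct. By \eqref{part} and Lemma \ref{mat}(a), the left supports of $S_x'(\xi\eta^*)$ and $S_y'(\xi'\eta'^*)$ are orthogonal whenever $\xi\perp\xi'$, regardless of $\eta$ and $\eta'$. Regard $\Mn$ as a subalgebra of $\MM$. For every projection $q\in\Mn$ and all $X,Y\in L_p(\MM)$ we get $T'(qX)^*T'((I-q)Y)=0$. It follows that
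$$
T'(qX)^*T'(Y)=T'(qX)^*T'(qY)=T'(X)^*T'(qY).
$$
By linearity, $T'(a^*X)^*T'(Y)=T'(X)^*T'(aY)$ for all $a\in\Mn$. In particular,
\begin{equation}\label{inv}
|T'(uX)|=|T'(X)|,\qquad u\in\un,\ X\in L_p(\MM).
\end{equation}

Suppose that $XY^*=0$, and let $e_{ij}$ be the matrix units of $\Mn$. Given $i$ and $j$, choose $u\in\un$ with $e_{jj}ue_{ii}=0$. Then $ue_{ii}X\perp e_{jj}Y$. Since $T'$ is separating, \eqref{inv} shows that $T'(e_{ii}X)$ and $T'(e_{jj}Y)$ have orthogonal right supports. Summing over $i$ and $j$ gives $T'X(T'Y)^*=0$.

The other implication for $T'$ follows by interchanging left and right throughout. When $\MM$ is replaced by $\MM^\op$, the vectors $\xi$ and $\eta$ exchange their roles, and $S_x''$ acquires the properties which we used for $S_x'$. Hence $T''$ is anti-direct.
\end{proof}

\begin{proposition}\label{split}
Every separating map $T\colon L_p(\MM)\to L_p(\NN)$ is the sum of a direct and an anti-direct map with mutually orthogonal ranges.
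\end{proposition}

\begin{proof}
We use \eqref{dec}. The images of the spaces $L_p(\MM^{(n)})$ are mutually orthogonal. Let $\ell_n$ be the supremum of the left supports of the elements of the $n$th image. On $L_p(\MM^{(1)})$ the map $T$ is direct, since in the abelian case each of the relations $XY^*=0$ and $X^*Y=0$ is equivalent to $X\perp Y$. Put $z_1=\ell_1$. For $n\ge2$, let $z_n\le\ell_n$ be the projection constructed in Lemma \ref{glue}. If $z=\sum_nz_n$, then $zT$ and $(1-z)T$ have the required properties on each summand, and hence on $L_p(\MM)$ by continuity.
\end{proof}

\section{Expectations for direct maps}

The passage from module maps to conditional expectations is the scheme of \cite{jrs}. We give a full proof, since we need it for all $p>0$ and for maps which are not isometric.

\begin{lemma}\label{mod}
If $T$ is direct, then there are normal $*$-homomorphisms $\lambda,\pi\colon\MM\to\NN$ such that
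$$
T(aXb)=\lambda(a)T(X)\pi(b),\qquad a,b\in\MM,\ X\in L_p(\MM).
$$
They can be chosen so that $r(T(\varphi^{1/p}))=\pi(s(\varphi))$ for all $\varphi\in\MM_*^+$.
\end{lemma}

\begin{proof}
For a projection $f\in\MM$, let $\pi(f)$ be the supremum of the projections $r(T(Xf))$, $X\in L_p(\MM)$. Since $T$ is direct, $ff'=0$ implies $\pi(f)\pi(f')=0$. From $T(X)=T(Xf)+T(X(1-f))$ we obtain $T(Xf)=T(X)\pi(f)$.

For each $b\in\MM$ there is at most one $y\in\pi(1)\NN\pi(1)$ such that $T(Xb)=T(X)y$ for all $X$. If $b=\sum_it_if_i$ is the spectral decomposition of a self-adjoint element with finite spectrum, then $y=\sum_it_i\pi(f_i)$ has this property, and $\|y\|\le\|b\|$. Any self-adjoint $b$ is the norm limit of a commuting sequence of such elements. The corresponding elements $y$ form a Cauchy sequence, and its limit works for $b$. Thus $y=\pi(b)$ exists for all $b\in\MM$, and uniqueness shows that $\pi$ is a $*$-homomorphism.

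If projections $f_\alpha$ increase to $f$, then $T(X)\pi(f_\alpha)$ converges both to $T(X)\pi(f)$ and to $T(X)\sup_\alpha\pi(f_\alpha)$. So $\pi$ is normal. We construct $\lambda$ in the same way from left supports.

Finally, let $e=s(\varphi)$. Clearly $r(T(\varphi^{1/p}))\le\pi(e)$. The reverse inequality holds because $T(a\varphi^{1/p})=\lambda(a)T(\varphi^{1/p})$ and $\MM\varphi^{1/p}$ is dense in $L_p(\MM)e$.
\end{proof}

\begin{lemma}\label{flow}
In the setting of Lemma \ref{mod}, let $\varphi\in\MM_*^+$, $e=s(\varphi)$, and define $\psi\in\NN_*^+$ by $\psi^{1/p}=|T(\varphi^{1/p})|$. Then
$$
\sigma_t^\psi(\pi(b))=\pi(\sigma_t^\varphi(b)),\qquad b\in e\MM e,\ t\in\mathbb R.
$$
\end{lemma}

\begin{proof}
Write $\sigma=\sigma^\varphi$ and $H=T(\varphi^{1/p})$. By normality, it suffices to treat entire elements $b$. For them \eqref{ana} gives $H\pi(b)=\lambda(\sigma_{-i/p}(b))H$. Applying this to $\sigma_{i/p}(b^*)$ and taking adjoints, we get $H^*\lambda(b)=\pi(\sigma_{-i/p}(b))H^*$. Since $H^*H=\psi^{2/p}$, it follows that
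\begin{equation}\label{gen}
\psi^{2/p}\pi(b)=\pi(\sigma_{-2i/p}(b))\,\psi^{2/p}.
\end{equation}

Let $g_m$ be the spectral projection of the operator $\psi\in L_1(\NN)$ for the interval $[1/m,m]$; it belongs to the core of $\NN$. The function
$$
G(\zeta)=\psi^{-i\zeta}g_m\,\pi(\sigma_\zeta(b))\,g_m\psi^{i\zeta},\qquad\zeta\in\CC,
$$
is entire and bounded on horizontal strips. By \eqref{gen}, applied to $\sigma_\zeta(b)$, we have $G(\zeta-2i/p)=G(\zeta)$. Hence $G$ is constant by Liouville's theorem. The projections $g_m$ increase to $s(\psi)=\pi(e)$. Letting $m\to\infty$ in $G(t)=G(0)$, we obtain $\psi^{-it}\pi(\sigma_t(b))\psi^{it}=\pi(b)$.
\end{proof}

\begin{proposition}\label{dir}
If $T$ is direct, then $T=wT_F$, where $F$ is a weighted expectation for a normal $*$-homomorphism $\pi$, and $w\in\NN$ satisfies $w^*w=\pi(1)$.
\end{proposition}

\begin{proof}
Let $\pi$ be as in Lemma \ref{mod}. The map $T$ vanishes on the $L_p$-space of the central summand $\ker\pi$, so we may assume that $\pi$ is injective. Choose $\varphi_i\in\MM_*^+$ whose supports $e_i$ are mutually orthogonal and sum to $1$. The elements $T(\varphi_i^{1/p})$ are mutually orthogonal. Let $w_i\psi_i^{1/p}$ be their polar decompositions. Since $s(\psi_i)=\pi(e_i)$, the sum $w=\sum_iw_i$ is a partial isometry with $w^*w=\pi(1)$. For a finite set $\alpha$ of indices, denote the sums over $\alpha$ by $\varphi_\alpha$, $\psi_\alpha$, and $e_\alpha$. Then $T(\varphi_\alpha^{1/p})=w\psi_\alpha^{1/p}$.

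Consider the weights $\Phi=\sum_i\varphi_i$ on $\MM$ and $\Psi=\sum_i\psi_i$ on $\pi(1)\NN\pi(1)$. Their modular groups restrict to those of $\varphi_\alpha$ and $\psi_\alpha$ on the corners given by $e_\alpha$ and $\pi(e_\alpha)$. L{e}mma \ref{f{l}ow} and normality therefore yield $\sigma_t^\Psi\circ\pi=\pi\circ\sigma_t^\Phi$. Moreover, $\Psi(\pi(e_\alpha))<\infty$, so $\Psi$ is semifinite on $\pi(\MM)$. By Lemma \ref{take}, there is a $\Psi$-preserving faithful normal conditional expectation $E\colon\pi(1)\NN\pi(1)\to\pi(\MM)$, and $\Psi\circ\pi=\Phi(c\,\cdot)$ for a nonsingular positive operator $c$ affiliated with the center of $\MM$.

The operator $c$ is bounded. Indeed, if $g\in\MM$ is a central projection, then $\pi(g)$ commutes with $\psi_i$ by Lemma \ref{flow}, so
$$
\varphi_i(cg)=\psi_i(\pi(g))=\|T(\varphi_i^{1/p}g)\|_p^p\le\|T\|^p\varphi_i(g)
$$
for all $i$. This implies $c\le\|T\|^p$.

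Let $F$ be the weighted expectation given by $\pi$, $E$, and $c$. For $y\in\NN$ we have
$$
\psi_\alpha(y)=\Psi\big(\pi(e_\alpha)y\pi(e_\alpha)\big)=\Psi\big(\pi(e_\alpha)E(\pi(1)y\pi(1))\pi(e_\alpha)\big)=\varphi_\alpha(F(y)).
$$
Thus, for all $b\in\MM$,
$$
T(\varphi_\alpha^{1/p}b)=w\,(\varphi_\alpha\circ F)^{1/p}\pi(b)=wT_F(\varphi_\alpha^{1/p}b).
$$
The elements $\varphi_\alpha^{1/p}b$ are dense in $L_p(\MM)$, so $T=wT_F$.
\end{proof}

\begin{theorem}\label{sep}
Let $0<p<\infty$. A map $T\colon L_p(\MM)\to L_p(\NN)$ is separating if and only if
\begin{equation}\label{form}
T=w\,(T_{F'}+T_{F''}),
\end{equation}
where $F'$ and $F''$ are weighted expectations for a normal $*$-homomorphism $\pi'$ and a normal $*$-antihomomorphism $\pi''$, $\pi'(1)\pi''(1)=0$, and $w^*w=\pi'(1)+\pi''(1)$. If $c'$ and $c''$ are the densities of $F'$ and $F''$, then
\begin{equation}\label{norm}
\|TX\|_p^p=\tr\big((c'+c'')|X|^p\big),\qquad X\in L_p(\MM).
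\end{equation}
\end{theorem}

\begin{proof}
Let $T$ be separating. Proposition \ref{split} and Proposition \ref{dir}, applied to $\MM$ and to $\MM^\op$, give $T=w'T_{F'}+w''T_{F''}$, where the two terms have mutually orthogonal ranges. Hence $w'\perp w''$, and we take $w=w'+w''$. Conversely, a map of the form \eqref{form} is separating by the module properties of $T_{F'}$ and $T_{F''}$. Equality \eqref{norm} follows from \eqref{tf}.
\end{proof}

\section{Automatic linearity}

The first lemma says that for $p\le1$ a metric rectangle is a parallelogram. For matrices and $p=1$, a robust statement about similar four-point configurations appears in \cite[Section 3]{rv}.

\begin{lemma}\label{rect}
Let $0<p\le1$. Suppose that $A,B,C\in L_p(\NN)$ and $s,t\ge0$ satisfy
$$
\|A\|_p^p=\|C-B\|_p^p=s,\quad\|B\|_p^p=\|C-A\|_p^p=t,\quad\|C\|_p^p=\|A-B\|_p^p=s+t.
$$
Then $C=A+B$.
\end{lemma}

\begin{proof}
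Put $A'=C-B$, $B'=C-A$, and $W=C-A-B=A'-A=B'-B$. The triangle inequality for $\|\cdot\|_p^p$ is an equality for each of the four sums
\begin{equation}\label{four}
A+B'=A'+B,\qquad A-B=A'-B'.
\end{equation}

Assume first that $p<1$. We claim that $\|X+Y\|_p^p=\|X\|_p^p+\|Y\|_p^p$ implies $X\perp Y$. Denote this number by $\kappa$; we may assume $\kappa>0$. Let $X=u|X|$ and $Y=v|Y|$ be the polar decompositions, and consider the elements
$$
R=\begin{bmatrix}u|X|^{1/2}&v|Y|^{1/2}\\0&0\end{bmatrix}\qquad\text{and}\qquad K=\begin{bmatrix}|X|^{1/2}&0\\|Y|^{1/2}&0\end{bmatrix}
$$
of $L_{2p}(\NN\otimes\Mn[2])$. We have $\|R\|_{2p}^{2p}=\||X^*|+|Y^*|\|_p^p\le\kappa$ and $\|K\|_{2p}^{2p}=\||X|+|Y|\|_p^p\le\kappa$, while $\|RK\|_p^p=\kappa$. By H\"older's inequality, both estimates are equalities. Changing the sign of $v$, or of the lower entry of $K$, does not affect these quasinorms. Since $2p\ne2$, Lemma \ref{clark} shows that the two columns of $R$ give orthogonal elements, and so do the two rows of $K$. This means that $X^*Y=0$ and $XY^*=0$, as claimed. By \eqref{four}, each of $A,A'$ is orthogonal to each of $B,B'$. Therefore $W^*W=(A'-A)^*(B'-B)=0$.

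Now let $p=1$. If a contraction $u\in\NN$ satisfies $\tr(u^*X)=\|X\|_1$, then
\begin{equation}\label{cs}
X=u|X|\qquad\text{and}\qquad u^*X=|X|.
\end{equation}
Indeed, let $X=u_0|X|$ and $\zeta=|X|^{1/2}$. Then $\|\zeta\|_2^2=\langle u_0\zeta,u\zeta\rangle=\langle u^*u_0\zeta,\zeta\rangle$, and the equality case of the Cauchy--Schwarz inequality gives $u_0\zeta=u\zeta$ and $u^*u_0\zeta=\zeta$. Let $u$ and $v$ be the partial isometries in the polar decompositions of $C$ and $A-B$. By \eqref{four}, we can apply \eqref{cs} to $u$ and each of $A,A',B,B'$, and to $v$ and each of $A,A',-B,-B'$. Thus
$$
u^*W=|A'|-|A|=v^*W\qquad\text{and}\qquad u^*W=|B'|-|B|=-v^*W.
$$
So $|A'|=|A|$, and $W=u(|A'|-|A|)=0$.
\end{proof}

The next proof uses the classical observation that an even orthogonally additive function on a Euclidean plane is quadratic, cf.\ \cite{gs}.

\begin{lemma}\label{aff}
If $\MM$ has no nonzero abelian summand, then every isometry $\phi\colon L_p(\MM)\to L_p(\NN)$ is affine.
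\end{lemma}

\begin{proof}
For $p>1$, metric midpoints in $L_p(\NN)$ are unique, so $\phi$ preserves midpoints and is affine. Assume that $p\le1$. If $X\perp Y$ and $Z$ is arbitrary, Lemma \ref{rect} gives
\begin{equation}\label{add}
\phi(Z+X+Y)+\phi(Z)=\phi(Z+X)+\phi(Z+Y).
\end{equation}
Denote $D_Z(V)=\phi(Z+V)+\phi(Z-V)-2\phi(Z)$. By \eqref{add},
\begin{equation}\label{sign}
D_Z(X+Y)=D_Z(X)+D_Z(Y)=D_Z(X-Y),\qquad X\perp Y.
\end{equation}

Fix a summand $\MM_0\otimes\Mn$ in \eqref{dec}, an element $x\in L_p(\MM_0)$, and two distinct indices $i,j\le n$. We place $2\times2$ matrices in the rows and columns $i,j$ of $\Mn$, and we denote the real orthogonal group by $O(2)$. If $u\in O(2)$, $q$ is a real $2\times2$ projection, and $t>0$, then $x\otimes tuq\perp x\otimes tu(I_2-q)$. So \eqref{sign} shows that $D_Z(x\otimes tu)$ does not change when $u$ is multiplied by the reflection $2q-I_2$. As reflections generate $O(2)$, the element $\delta_Z(t)=D_Z(x\otimes tu)$ is independent of $u\in O(2)$.

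For all $V$ and $V'$ we have the identity
$$
D_Z(V+V')+D_Z(V-V')=D_{Z+V}(V')+D_{Z-V}(V')+2D_Z(V).
$$
Take $V=x\otimes tI_2$. The right-hand side has the same value for $V'=V$ as for $V'=x\otimes t\rho$, where $\rho$ is the rotation by $\frac\pi2$. Comparing the left-hand sides, we get $\delta_Z(2t)=2\delta_Z(\sqrt2t)$ for all $t>0$. Hence $\delta_Z(2^kt)=4^k\delta_Z(t)$ for all $k\ge1$. But $\|\delta_Z(2^kt)\|_p^p\le2\|2^kV\|_p^p$, because $\phi$ is an isometry. Therefore $\delta_Z=0$ for every $Z$.

Let $V=x\otimes u$ with $u\in O(2)$, and write $\Delta_V(Z)=\phi(Z+V)-\phi(Z)$. We have just proved that $\Delta_V(Z)=\Delta_V(Z-V)$ for all $Z$. It follows that for all $Z,Z'$ and all positive integers $m$,
$$
m\big(\Delta_V(Z)-\Delta_V(Z')\big)=\big(\phi(Z+mV)-\phi(Z'+mV)\big)-\big(\phi(Z)-\phi(Z')\big).
$$
The right-hand side is bounded in $m$, so $\Delta_V$ is constant.

The set of all $V\in L_p(\MM)$ for which $\Delta_V$ is constant is a closed additive subgroup. Each of $2e_{ii}$ and $2e_{ij}$ is a sum of two elements of $O(2)$, so this subgroup contains all elements $x\otimes e_{ii}$ and $x\otimes e_{ij}$ from all summands. Since $\MM^{(1)}=0$, it is the whole space. Thus $\phi-\phi(0)$ is additive and continuous, and hence real-linear.
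\end{proof}

\begin{lemma}\label{real}
Suppose that $p\ne2$ and $\MM$ has no nonzero abelian summand. Let $R\colon L_p(\MM)\to L_p(\NN)$ be a real-linear isometry. Then $R(X)=R_1(X)+R_2(X^*)$, where $R_1$ and $R_2$ are separating maps with mutually orthogonal ranges.
\end{lemma}

\begin{proof}
Define bounded complex-linear maps $R_1$ and $R_2$ by
$$
R_1(X)=\tfrac12\big(R(X)-iR(iX)\big)\qquad\text{and}\qquad R_2(X^*)=\tfrac12\big(R(X)+iR(iX)\big).
$$
If $X\perp Y$, then by Lemma \ref{clark} each of $R(X),R(iX)$ is orthogonal to each of $R(Y),R(iY)$. So $R_1$ and $R_2$ are separating, and $X\perp Y$ implies $R_1(X)\perp R_2(Y^*)$.

It remains to prove the last relation for $X=x\otimes a$ and $Y=y\otimes b$ from the same summand in \eqref{dec}. For fixed $x$ and $y$, both
$$
R_1(X)R_2(Y^*)^*\qquad\text{and}\qquad R_2(Y^*)^*R_1(X)
$$
are complex-bilinear in $(a,b)$ and vanish when $a\perp b$. The tensors $\xi\otimes\xi'$ with $\xi\perp\xi'$ span $\CC^n\otimes\CC^n$. To see this, take distinct standard basis vectors $\epsilon_j,\epsilon_k$ and use $\epsilon_j\otimes\epsilon_k$ together with $(\epsilon_j+\mu\epsilon_k)\otimes(\epsilon_j-\mu\epsilon_k)$ for $\mu=1,i$. Consequently, the tensors $\xi\eta^*\otimes\xi'\eta'^*$ with $\xi\perp\xi'$ and $\eta\perp\eta'$ span $\Mn\otimes\Mn$, and both bilinear maps are zero.
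\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{nonlin}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a linear isometry. It is separating by Lemma \ref{clark}, so it has the form \eqref{form}, and \eqref{norm} gives $c'+c''=1$. Put $J=\pi'+\pi''$ and $F=F'+F''$. Then $F(J(b))=(c'+c'')b=b$ for all $b\in\MM$, and the support of $F$ is $J(1)$. Hence $(w,J,F)$ is admissible. The functionals $\varphi\circ F'$ and $\varphi\circ F''$ have orthogonal supports, so \eqref{typ} follows from \eqref{tf}.

Suppose that another admissible triple $(w_1,J_1,F_1)$ satisfies \eqref{typ}. The modulus of $T(\varphi^{1/p})$ determines $\varphi\circ F$, so $F_1=F$ and $J_1(1)=J(1)$. If $e=s(\varphi)$, then
$$
\varphi\big(F(1-J_1(e))\big)=\varphi(1-e)=0.
$$
Together with \eqref{tf}, this gives $J(e)=s(\varphi\circ F)\le J_1(e)$. Every projection $f\in\MM$ is an orthogonal sum of such supports, so $J(f)\le J_1(f)$ by normality. The same holds for $1-f$, and therefore $J=J_1$. Finally, $w$ and $w_1$ agree on all projections $J(s(\varphi))$, whose supremum is $J(1)$. Thus $w=w_1$.

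For the converse, let $(w,J,F)$ be admissible. Then $F(1)=F(J(1))=1$, so the positive maps $F$ and $J$ are contractive. Since $F\circ J=\mathrm{id}_\MM$, the map $\varphi\mapsto\varphi\circ F$ is a positive linear isometry $L_1(\MM)\to L_1(\NN)$. We apply the first part of the proof to this map, with $p=1$. Taking moduli, we find that $F=F'+F''$, where $F'$ and $F''$ are as in Theorem \ref{sep} and $c'+c''=1$. The support of $F$ is then $\pi'(1)+\pi''(1)=w^*w$. For the given value of $p$, formula \eqref{form} now defines a linear map which satisfies \eqref{typ} and is isometric by \eqref{norm}. It is unique because the elements $\varphi^{1/p}$ span $L_p(\MM)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlin}]
Every map of the stated form is an isometry, because $c$ is central and therefore
$$
\|c^{1/p}X\|_p^p+\|(1-c)^{1/p}X^*\|_p^p=\tr(c|X|^p)+\tr((1-c)|X|^p)=\|X\|_p^p.
$$

Conversely, let $\phi$ be an isometry. By Lemmas \ref{aff} and \ref{real}, we have $\phi(X)=\phi(0)+R_1(X)+R_2(X^*)$, where $R_1$ and $R_2$ are separating and have mutually orthogonal ranges. Write $R_1$ in the form \eqref{form} and put $c=c'+c''$. Replacing the densities by $c'/c$ and $c''/c$ on $s(c)\MM$, we obtain a linear isometry $T_1$ on $L_p(s(c)\MM)$ with $R_1(X)=T_1(c^{1/p}X)$. In the same way, $R_2(X)=T_2(d^{1/p}X)$ for a central $d\ge0$ and a linear isometry $T_2$ on $L_p(s(d)\MM)$. The ranges of $T_1$ and $T_2$ are the closures of those of $R_1$ and $R_2$, so they are mutually orthogonal. Hence $\|X\|_p^p=\tr((c+d)|X|^p)$ for all $X$, and $d=1-c$.
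\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{nonlin} fails, for a suitable $\NN$, whenever $\MM$ has a nonzero abelian summand $L_\infty(\mu)$. For the right constant $\gamma_p$, the map $f\mapsto\gamma_p\operatorname{Re}(e^{i\theta}f)$ is a real-linear isometry from $L_p(\mu)$ into $L_p(\mu\times d\theta)$, where $\theta\in[0,2\pi]$. Its linear and conjugate-linear parts are not orthogonal. For $p=1$ we can compose it with the isometry $h\mapsto1_{\{0<t<h\}}-1_{\{h<t<0\}}$ of real $L_1$-spaces, where $t$ is a new real variable. The result is not even affine.
\end{remark}

\begin{corollary}\label{cor}
Let $0<p<\infty$, $p\ne2$.
\begin{enumerate}[(a)]
\item A linear isometry $L_p(\MM)\to L_p(\NN)$ exists if and only if we can write $\MM=\MM'\oplus\MM''$ so that $\MM'\oplus(\MM'')^\op$ is isomorphic to the range of a faithful normal conditional expectation on a corner $e\NN e$.
\item If $p\ge1$, then the range of every linear isometry $T\colon L_p(\MM)\to L_p(\NN)$ is the range of a contractive projection.
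\end{enumerate}
\end{corollary}

\begin{proof}
The condition in (a) is sufficient by the facts recalled in Section 2. For the rest of the proof, let $T$ be a linear isometry written as in \eqref{form}. Put $g=s(c')$, $\MM'=g\MM$, $\MM''=(1-g)\MM$, and $e=\pi'(1)+\pi''(1-g)$. Since $c'+c''=1$, the map $\pi''$ is injective on $\MM''$. Compress an element of $e\NN e$ to the corners given by $\pi'(1)$ and $\pi''(1-g)$, and apply the conditional expectations which define $F'$ and $F''$. This is a faithful normal conditional expectation onto $\pi'(\MM')\oplus\pi''(\MM'')$, which proves (a).

For (b) it suffices to find a contractive left inverse of $T$. If $p=1$, we take $\omega\mapsto(w^*\omega)\circ J$. If $p>1$, let $q$ be the conjugate exponent and let $S=T_{F'}+T_{F''}$ act on $L_q(\MM)$. Then $S$ is an isometry, and
$$
\tr\big(w^*T(X)S(Y)\big)=\tr(c'XY)+\tr(c''YX)=\tr(XY)
$$
for all $X\in L_p(\MM)$ and $Y\in L_q(\MM)$. So we take $Z\mapsto S^*(w^*Z)$, where $S^*$ is the adjoint of $S$ under trace duality.
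\end{proof}

\end{document}
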